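\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\epsilon}
\def\lam{\lambda}
\def\Lam{\Lambda}
\def\cE{\mathcal E}
\def\cI{\mathcal I}
\def\cJ{\mathcal J}
\def\one{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title[Graded bipartite graphs and the Widom--Rowlinson model]{Counting independent sets in graded bipartite graphs, and the Widom--Rowlinson model at all fugacities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give polynomial-time counting and sampling algorithms for the Widom--Rowlinson model, the bipartite hard-core model of Euclidean space, in every dimension and at every pair of fugacities. Critical points and points of phase coexistence are included. In a box with Dobrushin boundary conditions, the birth-and-death dynamics has polynomial relaxation time and the partition function has an FPRAS. It follows that the infinite-volume pressure can be computed to within $\eps$ in time polynomial in $1/\eps$, and that the infinite-volume Gibbs measure can be sampled efficiently at almost all fugacities. These results come from a rapid mixing theorem for the hard-core model on a class of bipartite graphs in which the imbalance between the two sides varies monotonically along one direction. The proof uses no information about the phases of the model. It combines the FKG inequality with canonical paths that translate a configuration one particle at a time.
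\end{abstract}

\maketitle

\section{Introduction}

Can the independent sets of a bipartite graph be approximately counted in polynomial time? This is the problem \#BIS of Dyer, Goldberg, Greenhill and Jerrum~\cite{DGGJ}. Its difficulty comes from phase coexistence: at large fugacity a typical independent set favors one of the two sides, and local Markov chains can take exponential time to cross from one side to the other. The polynomial-time algorithms for this regime start from some knowledge of the phases. For geometric graphs such knowledge is available at very small or very large fugacity, but not in between.

We give an algorithm that needs no such knowledge. It applies to a class of bipartite graphs that contains fine discretizations of the Widom--Rowlinson model, a basic example of a continuum particle system with a phase transition, and for that model it covers the whole phase diagram.

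To be precise, let $G$ be a bipartite graph with sides $L$ and $R$, and give each vertex $v$ a \emph{fugacity} $\lam_v>0$. The hard-core model on $G$ and its partition function are
\[
\mu_G(I)=\frac{1}{Z(G)}\prod_{v\in I}\lam_v\,,\qquad Z(G)=\sum_{I\in\cI(G)}\prod_{v\in I}\lam_v\,,
\]
where $\cI(G)$ denotes the family of independent sets. A number $\hat Z$ is an \emph{$\eps$-relative approximation} to $Z$ if $|\log \hat Z-\log Z|\le\eps$. An \emph{FPRAS} finds one with probability at least $3/4$, in time polynomial in the size of the instance and $1/\eps$. An \emph{efficient sampler} produces, in the same time, a configuration whose law is within total variation distance $\eps$ of the target.

On graphs of maximum degree $\Delta$, Weitz~\cite{Weitz} gave an efficient algorithm below the tree uniqueness threshold $\lam_c(\Delta)\sim e/\Delta$. Above the threshold the problem is NP-hard on general graphs~\cite{Sly,SlySun} and \#BIS-hard on bipartite graphs~\cite{Cai}. The fastest published algorithm for arbitrary bipartite graphs on $n$ vertices, due to Liu and Yin~\cite{LiuYin}, takes time $\exp(\tilde O(n^{1/3}))$.

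Polynomial time is known in several special cases. Helmuth, Perkins and Regts~\cite{HPR} treat lattices at large fugacity, and Jenssen, Keevash and Perkins~\cite{JKP} treat expanders at large fugacity. Cannon and Perkins~\cite{CP} show that a large imbalance in degrees or fugacities suffices, because it makes one ground state dominant. Chen, Liu and Yin~\cite{CLY} reach the uniqueness threshold with a degree bound on one side only. More recently, all fugacities have been covered on random regular bipartite graphs and strong spectral expanders of large degree~\cite{KOT,NP}, and the whole non-uniqueness regime on random regular bipartite graphs of any fixed degree~\cite{GS}. These last results rely on the mean-field geometry of the graph.

Our starting point is the idea of~\cite{CP} that imbalance helps, but we use a different kind of imbalance. We do not ask that it be large. We ask that it vary monotonically along a direction in which the graph is translation invariant.

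\subsection{Algorithmic results}

Take a finite set of \emph{columns} $U=U_L\cup U_R$ and an integer $M\ge1$. Each column $u$ has an offset $o_u\in[0,1)$ and carries \emph{sites} $(u,i)$, $0\le i\le M+1$. The site $(u,i)$ lies in \emph{layer} $i$ and has \emph{height} $o_u+i$. An arbitrary set of pairs $uv$, with $u\in U_L$ and $v\in U_R$, is declared \emph{interacting}, and each such pair has an arbitrary range $r_{uv}\ge0$. Sites in columns $u$ and $v$ are adjacent if $uv$ is interacting and their heights differ by at most $r_{uv}$. Each site has a fugacity $\lam(u,i)\ge0$, and sites of fugacity zero are discarded. We impose two conditions.
\begin{itemize}
\item[(G1)] If $u\in U_L$ then $0=\lam(u,0)\le\lam(u,1)\le\dots\le\lam(u,M+1)$. If $u\in U_R$ then $\lam(u,0)\ge\lam(u,1)\ge\dots\ge\lam(u,M+1)=0$.
\item[(G2)] The sites that remain in layers $0$ and $M+1$ are isolated.
\end{itemize}
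The graph $G$ formed by the remaining sites of layers $1,\dots,M$ is a \emph{graded bipartite graph}. Informally, $L$ is favored at the top and $R$ at the bottom. The \emph{width} and the \emph{total fugacity} of $G$ are
\[
a=\sum_{u\in U}\max_i\lam(u,i)\,,\qquad m=\sum_{v\in V(G)}\lam_v\le aM\,.
\]
The width bounds the fugacity in a single layer. An interaction may span any number of layers, so small width does not mean weak interaction.

We use the following continuous-time form of Glauber dynamics. Each occupied vertex is vacated at rate $1$, and each vacant vertex $v$ with no occupied neighbor becomes occupied at rate $\lam_v$. This chain is reversible for $\mu_G$, and its Dirichlet form is
\[
\cE(\phi)=\sum_{I\in\cI(G)}\sum_{v\in I}\mu_G(I)\big(\phi(I)-\phi(I-v)\big)^2.
\]
Its \emph{relaxation time} is the least $T$ such that $\Var(\phi)\le T\cE(\phi)$ for all $\phi$.

\begin{theorem}
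\label{thmMain}
On a graded bipartite graph with $M$ layers, width $a$ and total fugacity $m$, the relaxation time of Glauber dynamics is at most
\[
6\cdot10^4\,e^{4a}(M+1)^2(m+1)^3\,.
\]
Consequently there are an FPRAS for $Z(G)$ and an efficient sampler for $\mu_G$, with running time polynomial in $|V(G)|$, $M$, $e^a$ and $1/\eps$.
\end{theorem}

The bound involves neither the degrees, nor the ranges, nor the graph of interacting pairs. Here are two examples, each with fugacity $\lam_L$ on $L$ and $\lam_R$ on $R$.

\begin{cor}
\label{corMain}
Fix $C>0$ and $d\ge2$. There are an FPRAS and an efficient sampler in each of the following cases.
\begin{enumerate}
\item $H$ is any bipartite graph on $k$ vertices, and $0\le\rho<M$ are integers. The side $L$ consists of the pairs $(u,i)$ with $u$ on the left of $H$ and $\rho<i\le M$. The side $R$ consists of the pairs $(v,j)$ with $v$ on the right of $H$ and $1\le j\le M-\rho$. They are adjacent if $uv\in E(H)$ and $|i-j|\le\rho$, and $\lam_L,\lam_R\le C\log(kM)/k$.
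\item $1\le\rho<\ell$ are integers. The sides $L$ and $R$ are copies of the sets of $x\in\{1,\dots,\ell\}^d$ with $x_d>\rho$ and with $x_d\le\ell-\rho$ respectively. Points on opposite sides are adjacent if their Euclidean distance is at most $\rho$, and $\lam_L,\lam_R\le C\ell^{1-d}\log\ell$.
\end{enumerate}
\end{cor}

Both cases go far beyond uniqueness. In (1) the degrees grow with $\rho$ while the bound on the fugacities does not shrink. In (2), with $\rho\approx\ell^{1-1/(2d)}$, the fugacities may exceed $\lam_c(\Delta)$ by a factor of order $\sqrt\ell$.

\subsection{The Widom--Rowlinson model}

The Widom--Rowlinson model~\cite{WR} has two species of particles in $\R^d$, $d\ge2$, which we again call $L$ and $R$, with fugacities $z_L,z_R>0$. A configuration is \emph{valid} if particles of opposite species are at distance greater than $1$. For bounded regions $D_L,D_R\subset\R^d$, let $P$ be the law of independent Poisson processes of intensity $z_L$ on $D_L$ and $z_R$ on $D_R$. The Gibbs measure and the partition function are
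\[
\mu(D_L,D_R)=P(\,\cdot\mid\text{valid})\,,\qquad Z(D_L,D_R)=e^{z_L|D_L|+z_R|D_R|}\,P(\text{valid})\,.
\]
This is the hard-core model on a continuous bipartite graph. The law of one species alone is the attractive area-interaction process of spatial statistics~\cite{BvL}.

The model has a phase transition: when $z_L=z_R$ is large there is an $L$-rich and an $R$-rich Gibbs measure~\cite{Ruelle,CCK}. Exact samplers based on monotonicity go back to~\cite{HLM}. To our knowledge, polynomial running times have been proved only in regimes of weak dependence, such as low fugacity; see~\cite{FGKKP}, whose discretization we follow.

We work in the box $[0,\ell]^d$, where $\ell\ge2$ is an integer, with \emph{Dobrushin boundary conditions}: the top face is lined with $L$-particles and the bottom face with $R$-particles. That is,
\begin{equation}
\label{eqDob}
D_L=[0,\ell]^{d-1}\times[1,\ell]\,,\qquad D_R=[0,\ell]^{d-1}\times[0,\ell-1]\,.
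\end{equation}
Write $\mu_\ell$ and $Z_\ell$ for the corresponding measure and partition function, and put
\[
z=z_L+z_R\,,\qquad N=(1+z)\ell^d\,.
\]
In the birth-and-death dynamics, particles die at rate $1$ and are born at rate $z_L$ or $z_R$ per unit volume wherever the result is valid.

\begin{theorem}
\label{thmWR}
For all $d\ge2$, $\ell\ge2$ and $z_L,z_R>0$, the following hold.
\begin{enumerate}
\item The birth-and-death dynamics has relaxation time $O(N^5)$. That is, for an absolute constant $C$ and every bounded measurable $\phi$,
\[
\Var_{\mu_\ell}(\phi)\le CN^5\,\E_{\mu_\ell}\sum_{x\in\omega}\big(\phi(\omega)-\phi(\omega-x)\big)^2.
\]
\item For fixed $d$ there are an FPRAS for $Z_\ell$ and an efficient sampler for $\mu_\ell$, with running time polynomial in $N$ and $1/\eps$.
\end{enumerate}
\end{theorem}

Here we count an arithmetic operation on real numbers, or a uniform draw from $[0,1]$, as one step.

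The boundary condition disappears in the infinite-volume limit, and so we also obtain algorithms for the bulk. The \emph{pressure} is
\[
p(z_L,z_R)=\lim_{\ell\to\infty}\ell^{-d}\log Z\big([0,\ell]^d,[0,\ell]^d\big)\,.
\]

\begin{theorem}
\label{thmBulk}
Fix $d\ge2$.
\begin{enumerate}
\item There is a randomized algorithm that, given any $z_L,z_R,\eps>0$, computes $p(z_L,z_R)$ to within $\eps$ with probability at least $3/4$, in time polynomial in $1+z$ and $1/\eps$.
\item For every $z_R$ and Lebesgue-almost every $z_L$, there is an algorithm that, given $w\ge1$ and $\eps>0$, outputs a configuration in $[0,w]^d$ in time polynomial in $w$ and $1/\eps$. The law of the output is within total variation distance $\eps$ of the restriction to $[0,w]^d$ of any translation-invariant Gibbs measure on $\R^d$.
\end{enumerate}
\end{theorem}

\subsection{Discussion}
\label{secDiscuss}

The proof can be read as a balance of forces. The $R$-particles push on the top of the box and the $L$-particles push on the bottom. In a metastable state these forces must balance, since otherwise the system could lower its free energy by drifting, and drifting can be done by local moves. But a state richer in $L$ than equilibrium pushes less on the top and more on the bottom. So such a state cannot be metastable. The theory of monotone Markov chains then rules out all other bottlenecks.

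The ingredients are classical. We use canonical paths~\cite{JS}, the Cheeger inequality~\cite{JS,LS}, and the existence of an increasing second eigenfunction~\cite{Nacu}. Shifting part of a configuration is a familiar device in Peierls arguments~\cite{GK} and in proofs of translation invariance~\cite{Richthammer}. Force balance is a standard sum rule for equilibrium fluids~\cite{HS}. The removal of metastability by a seeded boundary resembles threshold saturation in spatially coupled codes~\cite{KRU}. The step we add is to use the sum rule, through the FKG inequality, to bound the conductance of every increasing event.

We do not obtain an FPRAS for \#BIS. Every bipartite graph is graded with $M=1$: make each vertex a column, and take all ranges and offsets to be zero. The width is then the total fugacity, so replacing $e^a$ by a polynomial in $a$ in the running time would settle \#BIS. For Glauber dynamics the exponential is necessary, as complete bipartite graphs show. For the same reason the theorem gives no polynomial bound for the nearest-neighbor model on $\Z^d$ at constant fugacity, where a layer has large fugacity. The continuum escapes this because its layers can be made as thin as we like. It also remains open to find an FPRAS for the Widom--Rowlinson model with free or periodic boundary conditions in all directions.

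\section{Rapid mixing of Glauber dynamics}
\label{secMixing}

Order the independent sets of a bipartite graph by
\[
I\succeq I'\quad\Longleftrightarrow\quad I\cap L\supseteq I'\cap L\ \text{ and }\ I\cap R\subseteq I'\cap R\,.
\]
This makes $\cI(G)$ a distributive lattice, and $\mu=\mu_G$ satisfies $\mu(I\vee I')\mu(I\wedge I')=\mu(I)\mu(I')$. By the FKG inequality~\cite{FKG}, any two increasing functions have nonnegative covariance under $\mu$.

We write $\sum_{(I,v)}$ for a sum over all $I\in\cI(G)$ and $v\in I$. The boundary measure of an event $S\subseteq\cI(G)$ is
\[
Q(S)=\sum_{(I,v)}\mu(I)\,\big|\one_S(I)-\one_S(I-v)\big|=Q(S^c)\,.
\]
Two simple facts will be used repeatedly. Since $\mu(I)=\lam_v\mu(I-v)$, every function $f\ge0$ satisfies
\begin{equation}
\label{eqBirth}
\sum_{(I,v)}\mu(I)f(I-v)\le m\,\E f\,.
\end{equation}
Next, let $\tilde Z$ be the partition function for fugacities $0\le\tilde\lam_v\le\lam_v$. Expanding $\lam_v=\tilde\lam_v+(\lam_v-\tilde\lam_v)$ and dropping the constraints on the vertices that take the second term gives
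\begin{equation}
\label{eqCompare}
\tilde Z\ge Z\exp\Big(-\sum_v(\lam_v-\tilde\lam_v)\Big)\,.
\end{equation}

The first lemma is standard and holds for every bipartite graph. It says that only increasing events need to be examined.

\begin{lemma}
\label{lemCheeger}
Let $0<\Phi\le1$, and suppose $Q(S)\ge\Phi\,\mu(S)\mu(S^c)$ for every increasing event $S$. Then the relaxation time is at most $64(m+1)/\Phi^2$.
\end{lemma}

\begin{proof}
Run two copies of the dynamics with the same death times and the same birth attempts. This preserves $\succeq$, so the semigroup $P_t$ maps increasing functions to increasing functions. Let $g$ be the spectral gap, the reciprocal of the relaxation time. Increasing functions span all functions, so some increasing $f$ has a nonzero projection $\phi$ on the eigenspace of $g$. Then $\phi=\lim_{t\to\infty}e^{gt}(P_tf-\E f)$ is increasing.

Since $\E\phi=0$, the positive and negative parts of $\phi$ are both nonzero. Let $\psi$ be one whose support has measure at most $1/2$. Testing the eigenvalue equation against $\psi$ gives $\cE(\psi)\le g\,\E\psi^2$. Each set $\{\psi^2>t\}$, $t\ge0$, has measure at most $1/2$, and it or its complement is increasing. Hence
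\[
\sum_{(I,v)}\mu(I)\big|\psi(I)^2-\psi(I-v)^2\big|=\int_0^\infty Q(\{\psi^2>t\})\,dt\ge\frac\Phi2\,\E\psi^2.
\]
On the other hand, with $\nabla=|\psi(I)-\psi(I-v)|$ we have $|\psi(I)^2-\psi(I-v)^2|\le2\psi(I-v)\nabla+\nabla^2$. By Cauchy--Schwarz and~\eqref{eqBirth}, the left side is therefore at most $(2\sqrt{mg}+g)\,\E\psi^2$. So $2\sqrt{mg}\ge\Phi/4$ or $g\ge\Phi/4$, and in both cases $g\ge\Phi^2/(64(m+1))$.
\end{proof}

From now on $G$ is graded. For a vertex $x=(u,i)$ of $G$, define
\[
\theta(x)=\begin{cases}\lam(u,i-1)/\lam(u,i)&\text{if }x\in L,\\ \lam(u,i+1)/\lam(u,i)&\text{if }x\in R,\end{cases}
\]
which lies in $[0,1]$ by (G1). Put
\[
\alpha(I)=\prod_{x\in I\cap R}\theta(x)\,,\qquad\beta(I)=\prod_{x\in I\cap L}\theta(x)\,.
\]
The function $\alpha$ is increasing and $\beta$ is decreasing. They measure how freely the configuration can move up and down. The next lemma is the balance of forces.

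\begin{lemma}
\label{lemShift}
For every increasing event $S$,
\[
\Cov(\one_S,\alpha)-\Cov(\one_S,\beta)\le2e^a\,Q(S)\,.
\]
\end{lemma}

\begin{proof}
Let $\hat G$ be the graph on all sites of positive fugacity, including those of layers $0$ and $M+1$. For $K\in\cI(\hat G)$ let $w(K)=\prod_{x\in K}\lam(x)$. We extend a function $\phi$ on $\cI(G)$ to $\cI(\hat G)$ by $\phi(K)=\phi(K\cap V(G))$.

For a site $x=(u,i)$ with $i\le M$, write $x^+=(u,i+1)$ and $\lam^\circ(x)=\min\{\lam(x),\lam(x^+)\}$. Let $\cJ$ be the family of independent sets of $\hat G$ that consist of such sites with $\lam^\circ(x)>0$. For $J\in\cJ$ put
\[
w^\circ(J)=\prod_{x\in J}\lam^\circ(x)\,,\qquad J^+=\{x^+:x\in J\}\,.
\]
Adjacency depends only on columns and differences of heights, so $J^+\in\cI(\hat G)$.

We first compute two sums. By (G1), $\lam^\circ(x)=\lam(x)$ in the columns of $U_L$, and $\lam^\circ(x)=\lam(x^+)$ in the columns of $U_R$. By (G2), the sites of layers $0$ and $M+1$ can be summed out independently. Hence for every $\phi$,
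\begin{equation}
\label{eqTwoSums}
\sum_{J\in\cJ}w^\circ(J)\phi(J)=c_R\,Z\,\E[\phi\alpha]\,,\qquad
\sum_{J\in\cJ}w^\circ(J)\phi(J^+)=c_L\,Z\,\E[\phi\beta]\,,
\end{equation}
where $Z=Z(G)$ and
\[
c_R=\prod_{u\in U_R}\big(1+\lam(u,1)\big)\ge1\,,\qquad c_L=\prod_{u\in U_L}\big(1+\lam(u,M)\big)\ge1\,.
\]
Taking $\phi=1$ shows that $c_R\E\alpha=c_L\E\beta$. Now take $\phi=\one_S$. Since $\Cov(\one_S,\alpha)\ge0\ge\Cov(\one_S,\beta)$ by FKG, we get
\begin{equation}
\label{eqBalance}
\begin{aligned}
\frac1Z\sum_{J\in\cJ}w^\circ(J)\big(\one_S(J)-\one_S(J^+)\big)&=c_R\Cov(\one_S,\alpha)-c_L\Cov(\one_S,\beta)\\
&\ge\Cov(\one_S,\alpha)-\Cov(\one_S,\beta)\,.
\end{aligned}
\end{equation}

To bound the left side, we join $J$ to $J^+$ by a path. Order the sites by height, breaking ties by a fixed order of the columns. Then $x<x^+$, and $x<y$ if and only if $x^+<y^+$. Go through the elements $x$ of $J$ in decreasing order, each time removing $x$ and then inserting $x^+$. The states just before the removal and just after the insertion are
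\begin{align*}
K_x(J)&=\{y\in J:y\le x\}\cup\{y^+:y\in J,\ y>x\}\,,\\
K'_x(J)&=\{y\in J:y<x\}\cup\{y^+:y\in J,\ y\ge x\}\,.
\end{align*}
These sets have three properties.
\begin{enumerate}
\item They are independent. Two particles that have both moved, or have both stayed, keep their difference in height. If only one has moved, then it was at least as high as the other, so the difference has increased.
\item Their weight $w$ is at least $w^\circ(J)$, because each $y\in J$ sits at $y$ or at $y^+$.
\item $J$ is determined by $x$ and $K_x(J)$: lower every element above $x$ by one layer. Likewise it is determined by $x^+$ and $K'_x(J)$: lower every element that is at least $x^+$.
\end{enumerate}
Every step of the path is between sets $K$ and $K-v$ with $v\in K$. By (3), a given pair $(K,v)$ is used by at most one $J$ as a removal and by at most one $J$ as an insertion. Steps with $v\notin V(G)$ do not change $\one_S$. Using (2),
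\[
\sum_{J\in\cJ}w^\circ(J)\big|\one_S(J)-\one_S(J^+)\big|\le2\sum_{K\in\cI(\hat G)}\ \sum_{v\in K\cap V(G)}w(K)\big|\one_S(K)-\one_S(K-v)\big|\,.
\]
Each column has at most one site of positive fugacity in layers $0$ and $M+1$. Summing out these sites thus contributes a factor of at most $e^a$, and the right side is at most $2e^aZ\,Q(S)$. Together with~\eqref{eqBalance} this proves the lemma.
\end{proof}

If the fugacities are strictly monotone, every increasing event upsets the balance.

\begin{lemma}
\label{lemForce}
Suppose $\theta(x)\le e^{-\gamma}$ for all $x\in V(G)$. Then for every increasing event $S$,
\[
\Cov(\one_S,\alpha)-\Cov(\one_S,\beta)\ge(1-e^{-\gamma})\,e^{-a}\,\mu(S)\mu(S^c)\,.
\]
\end{lemma}

\begin{proof}
We may assume $0<\mu(S)<1$. By FKG, $\mu(\cdot\mid S)$ stochastically dominates $\mu$, which in turn dominates $\mu(\cdot\mid S^c)$. Strassen's theorem~\cite{Strassen} gives random sets $X\succeq W\succeq Y$ with these three laws. Then
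\[
\Cov(\one_S,\alpha)-\Cov(\one_S,\beta)=\mu(S)\mu(S^c)\,\E\big[\big(\alpha(X)-\alpha(Y)\big)+\big(\beta(Y)-\beta(X)\big)\big]\,,
\]
and both differences are nonnegative. Since $X\in S$ and $Y\notin S$, we always have $X\ne Y$. If they differ in $R$, then $\alpha(Y)\le e^{-\gamma}\alpha(X)$, so
\[
\alpha(X)-\alpha(Y)\ge(1-e^{-\gamma})\alpha(X)\ge(1-e^{-\gamma})\alpha(W)\,.
\]
If they differ in $L$, then in the same way $\beta(Y)-\beta(X)\ge(1-e^{-\gamma})\beta(W)$. As $\alpha,\beta\le1$, the expectation is at least $(1-e^{-\gamma})\,\E[\alpha(W)\beta(W)]$.

Finally, $Z\,\E[\alpha(W)\beta(W)]$ is the partition function for the fugacities $\lam(x)\theta(x)$. The sum of $\lam(x)(1-\theta(x))$ over a column $u$ telescopes to $\lam(u,M)$ if $u\in U_L$ and to $\lam(u,1)$ if $u\in U_R$. So~\eqref{eqCompare} gives $\E[\alpha(W)\beta(W)]\ge e^{-a}$.
\end{proof}

To prove Theorem~\ref{thmMain} we make the fugacities strictly monotone by a small tilt. The tilt appears only in the analysis.

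\begin{proof}[Proof of Theorem~\ref{thmMain}]
Set
\[
\gamma=\frac1{(M+1)(m+1)}\,,\qquad\Phi=\frac{\gamma e^{-2a}}{30}\,.
\]
We show that $Q(S)\ge\Phi\,\mu(S)\mu(S^c)$ for every increasing event $S$. Lemma~\ref{lemCheeger} then gives the bound on the relaxation time, since $64\cdot30^2\le6\cdot10^4$.

We may assume that $0<\mu(S)<1$ and $Q(S)\le\mu(S)\mu(S^c)$. By~\eqref{eqBirth},
\[
\E\big[|I|\,\one_S(I)\big]=\sum_{(I,v)}\mu(I)\one_S(I)\le Q(S)+m\,\mu(S)\le(m+1)\mu(S)\,.
\]
The same holds for $S^c$. So the mean of $|I|$ is at most $m+1$ conditional on either event.

Define new fugacities by
\[
\lam'(u,i)=\begin{cases}\lam(u,i)\,e^{-\gamma(M+1-i)}&\text{if }u\in U_L,\\ \lam(u,i)\,e^{-\gamma i}&\text{if }u\in U_R,\end{cases}
\]
and mark the corresponding quantities with a prime. These fugacities satisfy (G1) and (G2) and give the same graph, with width at most $a$ and $\theta'\le e^{-\gamma}$. Lemmas~\ref{lemShift} and~\ref{lemForce} yield
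\begin{equation}
\label{eqPrimed}
2e^aQ'(S)\ge\frac\gamma2\,e^{-a}\mu'(S)\mu'(S^c)\,.
\end{equation}
Let $\kappa=Z/Z'\ge1$. Since $e^{-1/(m+1)}\lam\le\lam'\le\lam$, we have
\[
\kappa\,e^{-|I|/(m+1)}\mu(I)\le\mu'(I)\le\kappa\,\mu(I)\,.
\]
The upper bound gives $Q'(S)\le\kappa Q(S)$. The lower bound and Jensen's inequality give $\mu'(S)\ge\kappa\mu(S)/e$ and $\mu'(S^c)\ge\kappa\mu(S^c)/e$. Substituting in~\eqref{eqPrimed},
\[
Q(S)\ge\frac{\kappa\gamma e^{-2a}}{4e^2}\,\mu(S)\mu(S^c)\ge\Phi\,\mu(S)\mu(S^c)\,.
\]

Next we turn to sampling. Let $T$ be the bound on the relaxation time, and start the dynamics from the empty set. As $\mu(\emptyset)=1/Z\ge e^{-m}$, the total variation distance from $\mu$ at time $t$ is at most $e^{m/2-t/T}$. So $t=T(m/2+\log(2/\eps))$ gives error $\eps/2$. The number of deaths and birth attempts to be simulated is Poisson with mean $t(|V(G)|+m)$, and truncating it at a polynomial bound costs another $\eps/2$.

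For counting, let $k=\lceil m\rceil+1$, and let $Z_j$ be the partition function with all fugacities in $U_R$ multiplied by $j/k$. Then $Z_k=Z(G)$ and $Z_0=\prod_{v\in L}(1+\lam_v)$. For $j\ge1$ the scaled model is graded with width at most $a$, so we can sample from it. Under the $j$th model, the $[0,1]$-valued variable $(1-1/j)^{|I\cap R|}$ has mean $Z_{j-1}/Z_j$, and this mean is at least $1/e$ by~\eqref{eqCompare}. By Hoeffding's inequality, $O(k^2\eps^{-2}\log k)$ samples of accuracy $O(\eps/k)$ for each $j$ give $(\eps/k)$-relative approximations to all these ratios, with probability at least $3/4$. Dividing $Z_0$ by their product gives the FPRAS.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corMain}]
In (1) the columns are the vertices of $H$, with offset $0$, and the interacting pairs are the edges of $H$, with range $\rho$. A left column has fugacity $\lam_L$ in the layers $i>\rho$, a right column has fugacity $\lam_R$ in the layers $i\le M-\rho$, and all other fugacities are zero. Then (G1) and (G2) hold, and $a\le C\log(kM)$.

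In (2) we take $M=\ell$, with one column of each side for every point of $\{1,\dots,\ell\}^{d-1}$. Columns of opposite sides at distance $t\le\rho$ interact with range $\sqrt{\rho^2-t^2}$. The fugacities are assigned as in (1), and $a\le2C\log\ell$.
\end{proof}

\section{The Widom--Rowlinson model}
\label{secWR}

We now approximate the model~\eqref{eqDob} by graded graphs of bounded width. Let $s\le1$ be the largest power of two with $z\ell^{d-1}s\le1$; this will be the thickness of a layer. Let $\delta\le\min\{s,1/\sqrt d\}$ be a power of two, and tile $\R^d$ by the cubic cells of the grid $\delta\Z^d$. Both $D_L$ and $D_R$ are unions of cells.

Call a configuration \emph{$\delta$-valid} if, for any two particles of opposite species, the centers of their cells are at distance greater than $1$. Define $\mu_{\ell,\delta}$ and $Z_{\ell,\delta}$ like $\mu_\ell$ and $Z_\ell$, with validity replaced by $\delta$-validity.

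Let $G_\delta$ be the bipartite graph whose sides are the cells of $D_L$ and the cells of $D_R$, two cells being adjacent when their centers are at distance at most $1$. Give the two sides fugacities $e^{z_L\delta^d}-1$ and $e^{z_R\delta^d}-1$. Then $Z_{\ell,\delta}=Z(G_\delta)$, and under $\mu_{\ell,\delta}$ the set of occupied cells has law $\mu_{G_\delta}$. Given this set, the occupied cells contain independent Poisson processes conditioned to be nonempty.

\begin{lemma}
\label{lemDiscrete}
The graph $G_\delta$ is graded, with $a\le2$ and $M,m\le2N$. Moreover, there is a constant $C_d$ such that if $\xi=C_dN^2\delta\le1/2$, then
\[
\|\mu_\ell-\mu_{\ell,\delta}\|_{TV}\le\xi\qquad\text{and}\qquad|\log Z_\ell-\log Z_{\ell,\delta}|\le2\xi\,.
\]
\end{lemma}

\begin{proof}
Take one column of each species for every cell of the slab $[0,\ell]^{d-1}\times[0,s]$. If the cell has center $c$, the column has offset $c_d/s$, and its site in layer $i$ is the cell translated upward by $(i-1)s$. Let $M=\ell/s$. Columns of opposite species at horizontal distance $t\le1$ interact with range $\sqrt{1-t^2}/s$. An $L$-site has fugacity $e^{z_L\delta^d}-1$ if its cell lies above $x_d=1$. An $R$-site has fugacity $e^{z_R\delta^d}-1$ if its cell lies below $x_d=\ell-1$. All other fugacities are zero.

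Condition (G1) is clear. Condition (G2) holds because layer $M+1$ lies above $x_d=\ell$ and layer $0$ lies below $x_d=0$. The resulting graph is $G_\delta$. Since $z\delta^d\le1$ and $e^t-1\le2t$ on $[0,1]$, we have $a\le2z\ell^{d-1}s\le2$ and $m\le2z\ell^d$. By the choice of $s$, $M\le\ell\max\{1,2z\ell^{d-1}\}\le2N$.

Let $B$ be the set of pairs $(x,y)\in D_L\times D_R$ whose distance is within $\sqrt d\,\delta$ of $1$. Its measure is at most $C_d\ell^d\delta$. Removing particles preserves both kinds of validity. So by the Mecke formula~\cite{LP}, under either measure the expected number of pairs of opposite particles in $B$ is at most $z_Lz_R|B|\le\xi$. On configurations with no such pair, the two kinds of validity agree. Hence the two measures coincide after conditioning on an event that has probability at least $1-\xi$ under each, and the ratio of the partition functions lies between $1-\xi$ and $(1-\xi)^{-1}$.
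\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmWR}]
For part (2), take $\delta$ of order $\eps/(C_dN^2)$. The graph $G_\delta$ has at most $2(\ell/\delta)^d$ vertices, which is polynomial in $N$ and $1/\eps$. Apply Theorem~\ref{thmMain} to $G_\delta$, and for sampling fill in the occupied cells as described above. Lemma~\ref{lemDiscrete} bounds the error.

For part (1), Theorem~\ref{thmMain} and Lemma~\ref{lemDiscrete} show that the relaxation time on $G_\delta$ is at most $C'N^5$, where $C'$ is an absolute constant. We let $\delta\to0$. Write $f$ and $f_\delta$ for the densities of $\mu_\ell$ and $\mu_{\ell,\delta}$ with respect to $P$. They are bounded by $e^{z\ell^d}$, and $f_\delta\to f$ almost surely. Let $\phi_\delta$ be the conditional expectation of $\phi$ under $P$ given which cells are occupied by each species. These $\sigma$-fields increase as $\delta$ decreases and almost surely determine the configuration, so $\phi_\delta\to\phi$ boundedly and almost surely.

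Let $\zeta$ be the intensity measure of $P$, on the disjoint union of $D_L$ and $D_R$. The fugacity of a cell is at most twice its $\zeta$-measure. Writing the Dirichlet form of $G_\delta$ in terms of births, we get
\[
\Var_{\mu_{\ell,\delta}}(\phi_\delta)\le2C'N^5\int\E_P\Big[f_\delta(\omega+x)\big(\phi_\delta(\omega+x)-\phi_\delta(\omega)\big)^2\Big]\,\zeta(dx)\,.
\]
By the Mecke formula, a $P$-null set of configurations is also null for $\omega+x$ under $P\otimes\zeta$. So dominated convergence gives the same inequality for $\mu_\ell$, $f$ and $\phi$. One more application of the Mecke formula turns the integral into $\E_{\mu_\ell}\sum_{x\in\omega}(\phi(\omega)-\phi(\omega-x))^2$.
\end{proof}

Finally we prove Theorem~\ref{thmBulk}. This needs only standard comparisons between boundary conditions.

\begin{proof}[Proof of Theorem~\ref{thmBulk}]
Let $\Lam=[0,\ell]^d$ and $\Lam^\circ=[1,\ell-1]^d$. The partition function increases with both regions, and adding volume $V$ to each region multiplies it by at most $e^{zV}$. Tiling $[0,k\ell]^d$ by translates of $\Lam$ gives
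\[
Z(\Lam^\circ,\Lam^\circ)^{k^d}\le Z\big([0,k\ell]^d,[0,k\ell]^d\big)\le Z(\Lam,\Lam)^{k^d}.
\]
Letting $k\to\infty$, we see that $p\ell^d$ lies between $\log Z(\Lam^\circ,\Lam^\circ)$ and $\log Z(\Lam,\Lam)$. So does $\log Z(D_L,D_R)$ whenever $\Lam^\circ\subseteq D_L,D_R\subseteq\Lam$. Since $|\Lam\setminus\Lam^\circ|\le2d\ell^{d-1}$,
\begin{equation}
\label{eqSurface}
\text{any two of these numbers differ by at most }2dz\ell^{d-1}.
\end{equation}
In particular $|\ell^{-d}\log Z_\ell-p|\le2dz/\ell$. Part (1) follows from Theorem~\ref{thmWR} with $\ell=2+\lceil4dz/\eps\rceil$.

For part (2), order configurations as in Section~\ref{secMixing}. The measure $\mu(D_L,D_R)$ is stochastically increasing in $D_L$ and decreasing in $D_R$. This follows by running two birth-and-death processes from the empty configuration with the same birth attempts and lifetimes, as in the proof of Lemma~\ref{lemCheeger}. Thus $\mu_\ell$ lies between $\mu^-=\mu(\Lam^\circ,\Lam)$ and $\mu^+=\mu(\Lam,\Lam^\circ)$. So does the restriction to $\Lam$ of any infinite-volume Gibbs measure $\nu$, because conditioning on the outside of $\Lam$ gives a measure $\mu(D_L,D_R)$ with $\Lam^\circ\subseteq D_L,D_R\subseteq\Lam$.

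Fix $z_R$ and write $z_L=e^h$. Let $\Delta_\ell(h)\ge0$ be the expected number of $L$-particles under $\mu^+$ minus the expected number under $\mu^-$. This is the derivative in $h$ of $\log Z(\Lam,\Lam^\circ)-\log Z(\Lam^\circ,\Lam)$. By~\eqref{eqSurface},
\[
\int_{h_0}^{h_1}\Delta_\ell(h)\,dh\le4d\,(e^{h_1}+z_R)\,\ell^{d-1}.
\]
Hence the sum of $\Delta_\ell(h)/\ell^{d-1/2}$ over $\ell=2,4,8,\dots$ is locally integrable in $h$. So for almost every $h$ there is a constant $K$ such that $\Delta_\ell(h)\le K\ell^{d-1/2}$ for all these $\ell$. Fix such an $h$.

The algorithm takes a power of two $\ell\ge2(w+2)$, samples $X$ from $\mu_\ell$, and picks $x$ uniformly in $[1,\ell-w-1]^d$. It outputs the part of $X$ in the window $x+[0,w]^d$, translated back to $[0,w]^d$.

To analyze it, let $\nu$ be a translation-invariant Gibbs measure and let $X'$ be the restriction to $\Lam$ of a sample from $\nu$. Couple $X$ and $X'$ so that both lie below a common sample from $\mu^+$. The expected number of $L$-particles that belong to only one of them is then at most $2\Delta_\ell(h)$. So the probability that their $L$-particles differ in the enlarged window $x+[-1,w+1]^d$ is at most
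\[
2K\ell^{d-1/2}\,\frac{(w+2)^d}{(\ell-w-2)^d}\le\frac{2^{d+1}K(w+2)^d}{\sqrt\ell}\,.
\]
Under both measures, given all the $L$-particles, the $R$-particles in the window form a Poisson process on the set of points at distance greater than $1$ from every $L$-particle. This conditional law depends only on the $L$-particles in the enlarged window. The displayed quantity therefore bounds the total variation distance between the output and the restriction of $\nu$ to $[0,w]^d$. It is at most $\eps/2$ for some $\ell$ polynomial in $w$ and $1/\eps$, and Theorem~\ref{thmWR} supplies $X$ with error $\eps/2$.
\end{proof}

\end{document}
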